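\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,url}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{An elementary proof of the direct summand theorem and its derived variant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Andr\'e's direct summand theorem, and Bhatt's derived variant of it, by classical commutative algebra. The theory of perfectoid rings, including Andr\'e's flatness lemma, is replaced by one explicit construction with noetherian rings. It makes the nilpotent elements of a complete intersection divisible by a prescribed power of $p$ in a finite cover that is again a complete intersection.
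\end{abstract}
\maketitle

\section{Introduction}

This paper gives a short proof, from textbook material, of the statement known as Hochster's direct summand conjecture.

\begin{theorem}[Andr\'e]
\label{thm:DSC}
A regular noetherian ring $A$ is a direct summand, as an $A$-module, of every ring $B \supset A$ that is finite over it.
\end{theorem}

Hochster \cite{Hochster} treated rings containing a field, and Heitmann \cite{Heitmann} treated dimension three. Andr\'e \cite{AndrePAL,AndreDSC} obtained the general case by means of perfectoid spaces. Bhatt \cite{Bhatt} then shortened the argument and extended it to proper maps, confirming a conjecture of de Jong. Our method gives this extension as well.

\begin{theorem}[Bhatt]
\label{thm:DDSC}
If $X$ is a scheme that is proper and surjective over a regular noetherian ring $A$, then $A \to R\Gamma(X,\cO_X)$ has a left inverse in $D(A)$.
\end{theorem}

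In equal characteristic, Theorem~\ref{thm:DDSC} goes back to \cite{Kovacs,BhattSplinters}.

\begin{remark}
Only the proofs are new, and the new step is Proposition~\ref{prop:key}. Theorem~\ref{thm:DSC} is deduced from Cohen's structure theorem, the Auslander--Buchsbaum formula, Krull's intersection theorem, and basic facts on regular sequences and valuations. There are no perfectoid rings, prisms, almost modules, infinite towers or big Cohen--Macaulay algebras, and ramified regular rings need no separate treatment. Theorem~\ref{thm:DDSC} needs in addition Chow's lemma and local duality. In residue characteristic $0$ both theorems are classical, and we recall the usual trace arguments for completeness.
\end{remark}

\begin{assumption}
In \S\ref{ss:earlier} and \S\ref{ss:present}, local rings are complete and noetherian, with algebraically closed residue field of characteristic $p>0$, and have no $p$-torsion. The ring $(A,\fm)$ is regular local, and $B$ is a domain.
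\end{assumption}

\subsection{The strategy of the earlier proofs}
\label{ss:earlier}

The proofs of Andr\'e and Bhatt begin with Andr\'e's flatness lemma, which adjoins all $p$-power roots of an element to a perfectoid ring while keeping the ring perfectoid and the extension almost faithfully flat modulo $p$. This lemma is proved with the approximation lemma and the structure of rational subsets of perfectoid spaces \cite[\S 2]{Bhatt}, or with prismatic cohomology \cite[\S 7.3]{BS}. Andr\'e combines it with his perfectoid Abhyankar lemma, and Bhatt with almost purity and a Riemann extension theorem. Tang \cite{Tang} gives a quick deduction of Theorem~\ref{thm:DDSC} from the theory in \cite{BS}.

The simplest earlier proof of Theorem~\ref{thm:DSC} that we know, and the closest to ours, is Ma's \cite{Ma}, which builds on \cite{AndreWF}. It needs the flatness lemma but not almost purity. Ma writes $B = C/\fp$, where $\fp$ is a minimal prime of a complete intersection $C$, and picks $g \notin \fp$ such that $g\fp$ is nilpotent. He applies the flatness lemma to $g$ and to the equations of $C$. The point is that perfectoid rings are reduced, so in a perfectoid $C$-algebra every root of $g$ annihilates $\fp$. This leads to a big Cohen--Macaulay $B$-algebra, and hence to the splitting.

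\subsection{The strategy of the present proof}
\label{ss:present}

We take from \cite{Ma} the choice of $C$, $\fp$ and $g$, and the idea of extracting roots of $g$. But we do not try to kill nilpotent elements. It is enough to make them $p$-adically small, and this can be done in a finite extension.

\begin{theorem}
\label{thm:nilIntro}
Let $C$ be a local complete intersection, and let $N \geq 1$. There is a finite extension $C \subset C'$ of local complete intersections such that every nilpotent element of $C$ lies in $p^N C'$.
\end{theorem}

To see where this comes from, write $C = P/(f_1,\dots,f_c)$ with $P$ a power series ring, and suppose that $p = \pi^p$ in $P$. In characteristic $p$ one would extract $p$-th roots of the coordinates and replace each $f_i$ by its $p$-th root. In mixed characteristic, extracting these roots only gives $f_i = r_i^p - p h_i$. We therefore add a variable $y_i$ and replace $f_i = 0$ by the two equations
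\[ r_i = \pi y_i, \qquad y_i^p = h_i. \]
Together they imply $f_i = 0$. The second makes the new ring finite over $C$. Each new variable comes with one extra equation, so the new ring is still a complete intersection. The first equation forces every $u \in C$ with $p \mid u^p$ to become divisible by $\pi$. Finitely many repetitions give Theorem~\ref{thm:nilIntro}.

Theorem~\ref{thm:DSC} follows quickly. Choose $C$ finite over $A$, adjoin $\gamma = g^{1/q}$ for a large $q$, and apply Theorem~\ref{thm:nilIntro} to get $\gamma\fp \subset p^N C'$. The ring $C'$ is a free $A$-module, and $\gamma$ has too small a valuation to lie in $\fm C'$. So some linear form $\lambda : C' \to A$ sends $\gamma$ to $1$, and $x \mapsto \lambda(\gamma x)$ splits $A \to B$ modulo $p^N$. As $N$ is arbitrary, $A \to B$ splits.

\subsection{Layout}
Section~\ref{sec:nil} contains the construction and proves Theorem~\ref{thm:nilIntro}. Section~\ref{sec:DSC} proves Theorem~\ref{thm:DSC}. Section~\ref{sec:DDSC} proves Theorem~\ref{thm:DDSC} by applying the same construction to a cone over $X$.

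\subsection{Notation}
\label{ss:notation}
Fix a prime $p$. A complete noetherian local ring is a \emph{complete intersection} if it is the quotient of a regular local ring by a regular sequence. The kernel of any surjection onto it from a regular local ring is then generated by a regular sequence \cite[Theorem 21.2]{Matsumura}. Such a ring is Cohen--Macaulay.

We call a ring $C$ \emph{good} if it is a complete noetherian local complete intersection, its residue field is algebraically closed of characteristic $p$, and $p$ is either zero or a nonzerodivisor in $C$. A \emph{cover} is a finite homomorphism $C \to C'$ of good rings that is surjective on spectra. Elements of $C$ keep their names in $C'$. We use three standard facts.
\begin{enumerate}
\item[(a)] Covers preserve dimension, and a composite of covers is a cover.
\item[(b)] A homomorphism from $C$ to an algebraically closed field extends to every cover of $C$. Indeed, some prime of the cover lies over the kernel, and the extension of residue fields is finite.
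\item[(c)] If $C$ is good and $F \in C[T]$ is monic of positive degree, then $C[T]/(F)$ is a finite product of local rings, each of which is a cover of $C$. Indeed, each factor is finite free over $C$. If $C = P/(f_1,\dots,f_c)$ with $P$ regular local and $f_1,\dots,f_c$ a regular sequence, the factor is cut out in a localization of $P[T]$ by the regular sequence formed by the $f_i$ and a monic lift of $F$.
\end{enumerate}

\section{Dividing nilpotent elements by $p$}
\label{sec:nil}

We begin with a single step of the construction.

\begin{proposition}
\label{prop:key}
Let $C$ be a good ring without $p$-torsion, and let $\pi \in C$ satisfy $\pi^p = p$. There is a cover $C \to C'$ such that every $u \in C$ with $u^p \in pC$ lies in $\pi C'$.
\end{proposition}

\begin{proof}
Let $k$ be the residue field of $C$, and $W$ its ring of Witt vectors. Each ring $W[p^{1/p^e}] = W[T]/(T^{p^e}-p)$ is a complete discrete valuation ring. By Cohen's structure theorem we can write
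\[ C = P/(f_1,\dots,f_c), \qquad P = W[p^{1/p}][[x_2,\dots,x_n]], \]
where $f_1,\dots,f_c$ is a regular sequence and $p^{1/p}$ maps to $\pi$. Thus $\dim C = n-c$. We write $\pi$ also for $p^{1/p} \in P$. The ring
\[ Q = W[p^{1/p^2}][[x_2^{1/p},\dots,x_n^{1/p}]] \]
is regular local of dimension $n$, and is finite free over $P$. Since $k$ is perfect, every element of $P$ becomes a $p$-th power in $Q/pQ$. So we can choose $r_i, h_i \in Q$ with $f_i = r_i^p - p h_i$. Put
\[ C' = Q[y_1,\dots,y_c]\big/\big(\pi y_i - r_i,\ \ y_i^p - h_i \ :\ 1 \leq i \leq c\big). \]

\emph{$C'$ is a finite extension of $C$.} In $Q[y_1,\dots,y_c]$ we have
\begin{equation}
\label{eq:key}
f_i \equiv p\,(y_i^p - h_i) \mod (\pi y_i - r_i).
\end{equation}
Hence the $f_i$ vanish in $C'$, and $C'$ is a $C$-algebra. It is finite because the $y_i$ satisfy monic equations over $Q$. After inverting $p$ we can eliminate $y_i = r_i/\pi$, and \eqref{eq:key} gives $C'[1/p] = Q[1/p]/(f_1,\dots,f_c)$. This is free of positive rank over $C[1/p]$. As $C$ has no $p$-torsion, $C \to C'$ is injective, and therefore surjective on spectra.

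\emph{$C'$ is good.} The ring $C'$ is nonzero and finite over $Q$, and $C'/\fm_Q C'$ is a quotient of $k[y_1,\dots,y_c]/(y_i^p - \bar h_i)$, which is local with residue field $k$. So $C'$ is complete local with residue field $k$. It is thus the quotient, by the $2c$ equations above, of the localization of $Q[y_1,\dots,y_c]$ at a maximal ideal over $\fm_Q$. That localization is regular of dimension $n+c$. Since $C'/pC'$ is finite over $C/pC$,
\[ \dim C'/pC' \leq n-c-1 = (n+c) - (2c+1). \]
The $2c$ equations followed by $p$ are therefore part of a system of parameters, hence a regular sequence \cite[Theorem 17.4]{Matsumura}. So $C'$ is a complete intersection without $p$-torsion.

\emph{Divisibility.} Suppose that $u^p \in pC$. Lift $u$ to $P$, and write $u^p \equiv \sum a_i f_i \bmod pP$ with $a_i \in P$. Choose $b_i \in Q$ with $b_i^p \equiv a_i \bmod pQ$, and set $w = u - \sum b_i r_i \in Q$. Then
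\[ w^p \equiv u^p - \sum b_i^p r_i^p \equiv u^p - \sum a_i f_i \equiv 0 \mod pQ. \]
Thus $(w/\pi)^p \in Q$. As $Q$ is a normal domain, $w \in \pi Q$. In $C'$ we get $u = w + \pi \sum b_i y_i \in \pi C'$.
\end{proof}

Iteration gives the following form of Theorem~\ref{thm:nilIntro}, which includes characteristic $p$. When $C$ has no $p$-torsion, all the covers used in its proof are injective.

\begin{theorem}
\label{thm:nil}
Let $C$ be a good ring, and let $N \geq 1$. There is a cover $C \to C'$ that maps the nilradical of $C$ into $p^N C'$.
\end{theorem}

\begin{proof}
If $p = 0$ in $C$, take a high power of the Frobenius $C \to C$. It is finite because $C$ is a quotient of a power series ring over a perfect field.

Assume that $C$ has no $p$-torsion. The same then holds for its covers. By (c) we may assume that $C$ contains $\pi$ with $\pi^p = p$. We claim that
\begin{equation}
\label{eq:iterate}
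u \in C,\ \ u^p \in p^m C \quad \Longrightarrow \quad u \in \pi^m C' \ \text{ for some cover } C' \text{ of } C.
\end{equation}
This is trivial for $m = 0$. For $m \geq 1$, Proposition~\ref{prop:key} gives $u = \pi u_1$ in a cover $C_1$. Then $p u_1^p \in p^m C_1$, so $u_1^p \in p^{m-1} C_1$, and the claim follows by induction, applied to $u_1 \in C_1$.

In particular, if $u^p$ is divisible by $p^{pm}$, then $u$ is divisible by $p^m$ in a cover. Now let $u$ be nilpotent, say $u^{p^e} = 0$. Then $u^{p^e}$ is divisible by $p^{p^e N}$. Removing one $p$-th power at a time, we find after $e$ steps a cover in which $u$ is divisible by $p^N$. Do this in turn for each of finitely many generators of the nilradical of $C$.
\end{proof}

\begin{remark}
The idea of enlarging a ring of mixed characteristic by fractions that have a $p$-power in the ring is Roberts' root closure \cite{Roberts}. The equations defining $C'$ resemble the first stage of a divided power or prismatic envelope, and complete intersection maps appear in the refined flatness lemmas of \cite[\S 7.3]{BS} and \cite[\S 2.3]{CS}. What makes Proposition~\ref{prop:key} elementary is that it does not attempt to describe a root closure or an envelope. Its output is a ring of the same kind as its input, so we can choose a new presentation and start again.
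\end{remark}

\section{The direct summand theorem}
\label{sec:DSC}

\begin{notation}
\label{not:A}
Until the end of the proof of Theorem~\ref{thm:small}, $(A,\fm)$ is a complete regular local ring with algebraically closed residue field of characteristic $p$. In particular, $A$ is good. Let $\Kbar$ be an algebraic closure of its fraction field. The $\fm$-adic order is a valuation on $A$, and we fix an extension $v : \Kbar \to \mathbf{Q} \cup \{\infty\}$. Then $v \geq 1$ on $\fm$, and $v \geq 0$ on elements integral over $A$.
\end{notation}

The next lemma is the setup of \cite{Ma}, with Theorem~\ref{thm:nil} in place of the flatness lemma.

\begin{lemma}
\label{lem:component}
Let $B \supset A$ be a domain that is finite over $A$. There are a cover $A \to C$, an $A$-algebra isomorphism $B \simeq C/\fp$, and an element $g \in C \smallsetminus \fp$ with the following property. For all $q, N \geq 1$, there are a cover $C \to C'$ and an element $\gamma \in C'$ such that
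\[ \gamma^q = g \qquad \text{and} \qquad \gamma\fp \subset p^N C'. \]
\end{lemma}

\begin{proof}
Choose finitely many algebra generators of $B$, and a monic equation over $A$ for each. Adjoin a root of each equation in turn as in (c), keeping the local factor through which the map to the domain $B$ factors. This gives a cover $C$ of $A$ and a surjection $C \to B$. Its kernel $\fp$ is a minimal prime, since $\dim C = \dim B$. Choose $g \notin \fp$ lying in all the other minimal primes. Then $g\fp$ consists of nilpotent elements.

Given $q$ and $N$, use (c) to find a cover of $C$ containing a root $\gamma$ of $T^q - g$. For $u \in \fp$, the element $(\gamma u)^q = g u^q$ is nilpotent, and hence so is $\gamma u$. Apply Theorem~\ref{thm:nil} to this cover.
\end{proof}

For Theorem~\ref{thm:DSC} we need only the case $b = 1$ of the next result. The general case has the same proof, and is used in \S\ref{sec:DDSC}.

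\begin{theorem}
\label{thm:small}
Let $B \subset \Kbar$ be a finite $A$-subalgebra, and let $b \in B$ satisfy $v(b) < 1$. Then some $A$-linear map $B \to A$ sends $b$ to $1$.
\end{theorem}

\begin{proof}
Take $C$, $\fp$ and $g$ from Lemma~\ref{lem:component}. Let $\rho : C \to B \subset \Kbar$ be the quotient map, and lift $b$ to $\tilde b \in C$. Since $\rho(g) \neq 0$, we can fix $q$ with $v(b) + v(\rho(g))/q < 1$.

Let $N \geq 1$, and take $C'$ and $\gamma$ from the lemma. By (b), $\rho$ extends to $C' \to \Kbar$. The image is integral over $A$, so $v \circ \rho \geq 1$ on $\fm C'$. But $v(\rho(\gamma \tilde b)) < 1$ by the choice of $q$. Hence $\gamma\tilde b \notin \fm C'$.

The local ring $C'$ is Cohen--Macaulay, finite over $A$, and of the same dimension as $A$. By the Auslander--Buchsbaum formula it is a free $A$-module. One coordinate of $\gamma\tilde b$ in a basis is a unit, so there is an $A$-linear map $\lambda : C' \to A$ with $\lambda(\gamma\tilde b) = 1$. The $A$-linear map $\mu_N : C \to A$ given by $\mu_N(x) = \lambda(\gamma x)$ satisfies
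\[ \mu_N(\tilde b) = 1 \qquad \text{and} \qquad \mu_N(\fp) \subset p^N A. \]

Let $u_1,\dots,u_s$ generate $\fp$ as an $A$-module, and consider the submodule
\[ L = \big\{ (\mu(\tilde b), \mu(u_1), \dots, \mu(u_s)) \ :\ \mu \in \Hom_A(C,A) \big\} \subset A^{s+1}. \]
It does not depend on $N$, and we have shown that $(1,0,\dots,0) \in L + p^N A^{s+1}$ for every $N$. Krull's intersection theorem for $A^{s+1}/L$ gives $(1,0,\dots,0) \in L$. The corresponding $\mu$ kills $\fp$, and induces the required map $B \to A$.
\end{proof}

It remains to make the usual reductions.

\begin{lemma}
\label{lem:reduce}
It suffices to prove Theorems~\ref{thm:DSC} and \ref{thm:DDSC} when $A$ is complete local with algebraically closed residue field.
\end{lemma}

\begin{proof}
Let $M$ be $B$ or $R\Gamma(X,\cO_X)$. It is a bounded complex with finitely generated cohomology. The map $A \to M$ splits exactly when the induced map $\Hom_{D(A)}(M,A) \to A$ is surjective. Formation of this map commutes with flat base change, which also preserves the hypotheses on $B$ and $X$. So we may localize $A$, and then replace it by a regular local ring that is faithfully flat over it. By \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}, there is a flat local map $A \to A'$ of noetherian local rings such that $A'/\fm A'$ is an algebraic closure of $A/\fm$. Such an $A'$ is regular, and we take its completion.
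\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DSC}]
Take $A$ as in Lemma~\ref{lem:reduce}. A splitting for a quotient of $B$ gives one for $B$. Dividing by a prime lying over $(0)$, we may thus assume that $B$ is a domain. If the residue characteristic is $0$, the field trace divided by the degree maps $B$ to the normal ring $A$, and is a splitting. Otherwise embed $B$ in $\Kbar$ over $A$, and apply Theorem~\ref{thm:small} with $b = 1$.
\end{proof}

\section{The derived direct summand theorem}
\label{sec:DDSC}

We shall move the obstruction to splitting into the local cohomology of a cone over $X$, in a degree below the dimension of the cone. This use of the Sancho de Salas sequence is borrowed from \cite{MaTor} and \cite[Proposition 3.7]{MaSchwede}; see also \cite{Schwede}. Those arguments rely on the vanishing of maps of Tor or on weakly functorial big Cohen--Macaulay algebras. We use instead the following consequence of Lemma~\ref{lem:component}.

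\begin{proposition}
\label{prop:kill}
Let $(S,\fn)$ be a complete noetherian local domain with algebraically closed residue field of characteristic $p$. There is a nonzero $g \in S$ with the following property. Let $\xi \in H^i_\fn(S)$ with $i < \dim S$, let $q \geq 1$, and let $\sigma : S \to \Omega$ be a homomorphism to an algebraically closed field of the same characteristic as $S$. Then there are a finite $\sigma(S)$-subalgebra $B' \subset \Omega$ and an element $b \in B'$ with $b^q = \sigma(g)$, such that the $S$-linear map $b\sigma : S \to B'$ sends $\xi$ to $0$ in $H^i_\fn(B')$.
\end{proposition}

\begin{proof}
By Cohen's theorem \cite[Theorem 29.4]{Matsumura}, $S$ is finite over a complete regular local subring with the same residue field. Lemma~\ref{lem:component} therefore gives $S = C/\fp$ and $g \in C \smallsetminus \fp$. We show that the image of $g$ in $S$ works.

Choose $N \geq 1$ with $p^N \xi = 0$, and take $C'$ and $\gamma$ from the lemma. By (b), the composite $C \to S \to \Omega$ extends to $C' \to \Omega$. Let $\fp'$ and $B'$ be the kernel and image of this extension, and let $b$ be the image of $\gamma$. We obtain a commutative diagram of $C$-modules with exact rows
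\[ \xymatrix{
0 \ar[r] & \fp \ar[r] \ar[d]^{\gamma} & C \ar[r] \ar[d]^{\gamma} & S \ar[r] \ar[d]^{b\sigma} & 0 \\
0 \ar[r] & \fp' \ar[r] & C' \ar[r] & B' \ar[r] & 0.
} \]
The left vertical map equals $p^N \theta$ for a $C$-linear map $\theta : \fp \to \fp'$. Indeed, if $S$ has characteristic $p$, then so does $C$; hence $\gamma\fp = 0$, and we take $\theta = 0$. Otherwise $p \notin \fp'$, so $p$ is a nonzerodivisor in $C'$. Then $\theta(u) = \gamma u/p^N$ is well defined, and lies in $\fp'$ because $\fp'$ is prime.

Take local cohomology at the maximal ideal $\fm_C$ of $C$; on $S$-modules this agrees with $H^*_\fn$. If $\partial$ and $\partial'$ are the connecting maps of the two rows, then
\[ \partial'\big((b\sigma)(\xi)\big) = p^N \theta(\partial \xi) = \theta\big(\partial(p^N\xi)\big) = 0. \]
Since $C'$ is Cohen--Macaulay of dimension $\dim S > i$ and finite over $C$, we have $H^i_{\fm_C}(C') = 0$. So $\partial'$ is injective on $H^i_\fn(B')$, and $(b\sigma)(\xi) = 0$.
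\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DDSC}]
Take $(A,\fm)$ as in Lemma~\ref{lem:reduce}, and put $d = \dim A$. The module $H^d_\fm(A)$ is injective. For a bounded complex $M$ with finitely generated cohomology, local duality \cite[V.6]{Hartshorne} says that
\[ \Hom_{D(A)}(M,A) \to \Hom_A\big(H^d_\fm(M), H^d_\fm(A)\big) \]
is bijective. It is therefore enough to prove that
\begin{equation}
\label{eq:inj}
H^d_\fm(A) \to H^d_\fm\big(R\Gamma(X,\cO_X)\big)
\end{equation}
is injective. This is clear if $d = 0$, so let $d \geq 1$. We may replace $X$ by any proper surjective $A$-scheme that maps to it. By Chow's lemma, we may thus assume that $X$ is closed in $\mathbf{P}^n_A$.

\medskip
\emph{Residue characteristic $p$.} We use Notation~\ref{not:A}. Choose a point $[s_0 : \dots : s_n] \in X(\Kbar)$, scaled so that the $s_j$ are integral over $A$. Then $B = A[s_0,\dots,s_n]$ is a complete local domain, finite over $A$. Let $S$ be the image of
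\[ A[[T_0,\dots,T_n]] \to B[[t]], \qquad T_j \mapsto s_j t, \]
and let $J = (s_0 t,\dots,s_n t) \subset S$. The ring $S$ is a complete noetherian local domain with maximal ideal $\fn = \fm S + J$. We have $S/J = A$ and $J \neq 0$, so $\dim S > d$.

The elements $s_j t$ satisfy the homogeneous equations of $X$. They therefore define an $A$-morphism from $U = \Spec(S) \smallsetminus V(J)$ to $X$. Applying $R\Gamma_\fm$ to the triangle $R\Gamma_J(S) \to S \to R\Gamma(U,\cO_U)$ gives an exact sequence
\[ H^d_\fn(S) \to H^d_\fm(S) \to H^d_\fm\big(R\Gamma(U,\cO_U)\big). \]
Let $\eta$ lie in the kernel of \eqref{eq:inj}, and let $\eta_S$ be its image in $H^d_\fm(S)$. Since $U$ maps to $X$, the class $\eta_S$ dies in the last group. So it is the image of some $\xi \in H^d_\fn(S)$.

Take $g \in S$ from Proposition~\ref{prop:kill}, and write $g = t^e(\beta + t h)$ with $0 \neq \beta \in B$ and $h \in B[[t]]$. Let $a$ be a high power of a nonzero element of $\fm$, so that $\beta \notin aB$ by Krull's theorem. Substituting $t = a$ defines an $A$-algebra map $\sigma : S \to B \subset \Kbar$ with $\sigma(g) \neq 0$. Apply the proposition to $\xi$, $\sigma$ and an integer $q > v(\sigma(g))$. The resulting ring $B' \subset \Kbar$ is finite over $A$, because $\sigma(S) \subset B$ is. The resulting element $b$ has $v(b) < 1$.

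The map $b\sigma : S \to B'$ kills $\xi$. The transformation $H^d_\fn \to H^d_\fm$ is natural on $S$-modules, so $b\sigma$ also kills $\eta_S$. Thus the $A$-linear map $A \to B'$ sending $1$ to $b$ kills $\eta$. This map has a left inverse by Theorem~\ref{thm:small}. Hence $\eta = 0$.

\medskip
\emph{Residue characteristic $0$.} Here the argument is classical. Replace $X$ by the reduced closure of a closed point of its generic fibre. By flattening \cite[I, Th\'eor\`eme 5.2.2]{RG}, there is a blowup $Y \to \Spec(A)$ in a nonzero ideal such that the strict transform $X'$ of $X$ is flat over $Y$. The normalization of $Y$ is finite over $Y$, as $A$ is excellent, so after base change we may assume that $Y$ is normal. The map $X' \to Y$ is proper and flat with finite nonempty generic fibre, hence finite locally free of positive rank. Its trace divided by the rank splits $R\Gamma(Y,\cO_Y) \to R\Gamma(X',\cO_{X'})$.

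Regular local rings are pseudo-rational \cite[\S 4]{LT}: the map $H^d_\fm(A) \to H^d_\fm(R\Gamma(Y,\cO_Y))$ is injective whenever $Y$ is normal, and proper and birational over $A$. So \eqref{eq:inj} is injective for $X'$, and therefore for $X$.
\end{proof}

\begin{remark}
Multipliers of small valuation, as in Theorem~\ref{thm:small} and Proposition~\ref{prop:kill}, come from the work of Hochster and Huneke \cite{HH} and of Heitmann \cite{Heitmann}. Closely related statements in mixed characteristic, on colon-capturing and on ideals of regular rings, were proved with perfectoid methods by Heitmann and Ma \cite{HM}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AndrePAL} Y.~Andr\'e, \emph{Le lemme d'Abhyankar perfecto\"ide}, Publ. Math. IH\'ES \textbf{127} (2018), 1--70.

\bibitem{AndreDSC} Y.~Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. IH\'ES \textbf{127} (2018), 71--93.

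\bibitem{AndreWF} Y.~Andr\'e, \emph{Weak functoriality of Cohen--Macaulay algebras}, J. Amer. Math. Soc. \textbf{33} (2020), 363--380.

\bibitem{BhattSplinters} B.~Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012), 1757--1786.

\bibitem{Bhatt} B.~Bhatt, \emph{On the direct summand conjecture and its derived variant}, Invent. Math. \textbf{212} (2018), 297--317.

\bibitem{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022), 1135--1275.

\bibitem{CS} K.~\v{C}esnavi\v{c}ius and P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math. \textbf{199} (2024), 51--180.

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES \textbf{11} (1961).

\bibitem{Hartshorne} R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. \textbf{20}, Springer, 1966.

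\bibitem{Heitmann} R.~Heitmann, \emph{The direct summand conjecture in dimension three}, Ann. of Math. \textbf{156} (2002), 695--712.

\bibitem{HM} R.~Heitmann and L.~Ma, \emph{Extended plus closure in complete local rings}, arXiv:1708.05761.

\bibitem{Hochster} M.~Hochster, \emph{Contracted ideals from integral extensions of regular rings}, Nagoya Math. J. \textbf{51} (1973), 25--43.

\bibitem{HH} M.~Hochster and C.~Huneke, \emph{Tight closure and elements of small order in integral extensions}, J. Pure Appl. Algebra \textbf{71} (1991), 233--247.

\bibitem{Kovacs} S.~Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000), 187--191.

\bibitem{LT} J.~Lipman and B.~Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c{c}on--Skoda about integral closures of ideals}, Michigan Math. J. \textbf{28} (1981), 97--116.

\bibitem{MaTor} L.~Ma, \emph{The vanishing conjecture for maps of Tor and derived splinters}, J. Eur. Math. Soc. \textbf{20} (2018), 315--338.

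\bibitem{Ma} L.~Ma, \emph{A short proof of the direct summand theorem via the flatness lemma}, note, \url{https://www.math.purdue.edu/~ma326/DSC.pdf}.

\bibitem{MaSchwede} L.~Ma and K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. \textbf{170} (2021), 2815--2890.

\bibitem{Matsumura} H.~Matsumura, \emph{Commutative ring theory}, Cambridge Stud. Adv. Math. \textbf{8}, Cambridge University Press, 1986.

\bibitem{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem{Roberts} P.~Roberts, \emph{The root closure of a ring of mixed characteristic}, preprint, 2008.

\bibitem{Schwede} K.~Schwede, \emph{Factoring maps to big Cohen--Macaulay algebras through blowups}, arXiv:2607.08965.

\bibitem{Tang} L.~Tang, \emph{Direct summand theorem by arc cohomology}, note, \url{https://web.math.princeton.edu/~longket/Direct_summand_theorem_by_arc_cohomology.pdf}.

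\end{thebibliography}

\end{document}
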